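# The Robin fundamental gap conjecture is false, and holds up to a constant only in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Andrews, Clutterbuck and Hauer conjectured that the interval minimizes the spectral gap of the Robin Laplacian among convex domains of given diameter. We disprove this for every parameter $\alpha>0$ and every dimension $n\ge2$. For $n\ge3$ there is no positive lower bound at all: the smallest gap at inradius $r$ is $\exp(-\Theta(r^{-1/2}))$. In the plane we determine the gap of every convex domain up to absolute constants, which proves the conjecture up to a constant factor. We also find the sharp bound for collapsing planar domains: it is the gap of the interval with parameter $\pi\alpha/4$. Finally, we disprove Smits's monotonicity conjecture and Laugesen's concavity conjecture in every dimension $n\ge2$.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a bounded convex domain of diameter $D$, and let $\alpha\ge0$. The Robin eigenvalues $\lambda_1<\lambda_2\le\cdots$ are those of the form

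$$Q(v)=\int_\Omega|\nabla v|^2+\alpha\int_{\partial\Omega}v^2,\qquad v\in H^1(\Omega).$$

Write $\Gamma(\Omega;\alpha)=\lambda_2-\lambda_1$, and let $\gamma(D;\alpha)$ be the gap of an interval of length $D$.

Payne and Weinberger [PW] (see also [Be]) proved $\Gamma(\Omega;0)\ge\pi^2/D^2=\gamma(D;0)$. Andrews and Clutterbuck [AC] proved the Dirichlet counterpart, $\Gamma(\Omega;\infty)\ge3\pi^2/D^2=\gamma(D;\infty)$. The intermediate case is the following.

**Robin gap conjecture** (Andrews, Clutterbuck and Hauer [ACH1, §10]; see also [L] and [K, Conjecture 1]). *For every bounded convex $\Omega$ and every $\alpha>0$, $\ \Gamma(\Omega;\alpha)\ge\gamma(D;\alpha)$.*

### Previous results

- The conjecture holds for rectangular boxes [L]. Its one-dimensional version with a convex potential also holds [ACH2, AK].
- The Dirichlet proof does not carry over, because Robin ground states need not be log-concave [ACH1].
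- On a smooth uniformly convex domain, the ground state is log-concave once $\alpha$ exceeds a threshold depending on the domain [CF, R]. This gives $\Gamma\ge\pi^2/D^2$ in that range.
- The extension of the conjecture to $\alpha<0$ is false [K].

To my knowledge, for no $\alpha\in(0,\infty)$ and $n\ge2$ was there either a counterexample or a positive lower bound depending only on $n,\alpha,D$.

Three related problems concern a fixed convex domain.

- Smits [S] conjectured that $\Gamma(\Omega;\alpha)$ increases with $\alpha>0$. This is known for boxes and balls [S, L, DS1].
- Laugesen [L, Conjecture C] conjectured that $\lambda_2$ is concave in $\alpha>0$.
- Dai and Sun [DS2] showed that $\lambda_2/\lambda_1$ need not decrease in $\alpha$ on nonconvex domains, and asked whether it does on convex ones.

### New results

**Theorem 1.** *Fix $n\ge3$, $\alpha>0$ and $D>0$. There are $c,C>0$ such that, for all small $r>0$,*

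$$e^{-C/\sqrt r}\le\inf\{\Gamma(\Omega;\alpha):\Omega\subset\mathbb R^n\text{ convex},\ \operatorname{diam}\Omega=D,\ \operatorname{inradius}\Omega\ge r\}\le e^{-c/\sqrt r}.$$

*In particular, the infimum of the gap over convex domains of diameter $D$ is zero.*

For a planar convex domain of minimal width $w$, choose coordinates in which

$$\Omega=\{x\in I,\ a(x)<y<b(x)\}\subset\{|y|<w/2\},\qquad h=b-a.$$

The function $h$ is concave. Also $\max_{\bar I}h=w$, because $\bar\Omega-\bar\Omega$ contains the closed disc of radius $w$ about the origin. Put

$$\mu=\lambda_1((0,w);\alpha),\qquad W=\mu\,(1-h/w),\qquad J_t=\{x\in I:W(x)<t\}.$$

Since $W$ is convex with minimum $0$, the length $|J_t|$ is positive, nondecreasing and concave in $t>0$. Hence there is a unique $L=L(\Omega;\alpha)$ with

$$|J_{1/L^2}|=L .$$

This length satisfies $L\le D$ and is nonincreasing in $\alpha$. It is a Robin version of the length scale that Jerison [J] introduced for the Dirichlet problem.

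**Theorem 2.** *There are absolute constants $c,C>0$ such that, for every bounded convex $\Omega\subset\mathbb R^2$ and every $\alpha\ge0$,*

$$cL^{-2}\le\Gamma(\Omega;\alpha)\le CL^{-2}.$$

*Consequently $\Gamma(\Omega;\alpha)\ge c/D^2$, and $\Gamma(\Omega;\alpha')\ge(c/C)\,\Gamma(\Omega;\alpha)$ whenever $\alpha'\ge\alpha$.*

So in the plane, both the gap conjecture and Smits's conjecture hold up to an absolute factor. Neither holds exactly.

**Theorem 3.** *For all $\alpha>0$ and $D>0$,*

$$\lim_{w\to0}\ \inf\{\Gamma(\Omega;\alpha):\Omega\subset\mathbb R^2\text{ convex},\ \operatorname{diam}\Omega=D,\ \operatorname{width}\Omega\le w\}=\gamma\Big(D;\frac{\pi\alpha}4\Big)<\gamma(D;\alpha).$$

*Thin stadiums approach this limit.*

**Theorem 4.**

(a) *For every $n\ge2$ there is a convex polytope in $\mathbb R^n$ with $\Gamma(\alpha_2)<\Gamma(\alpha_1)$ for some $0<\alpha_1<\alpha_2$.*

(b) *For every $n\ge2$ there is a convex polytope in $\mathbb R^n$ on which $\lambda_2$ is not concave in $\alpha>0$.*

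(c) *For every $n\ge3$ there is a convex polytope in $\mathbb R^n$ on which $\lambda_2/\lambda_1$ is not decreasing in $\alpha>0$.*

I do not determine the best constant in Theorem 2. In particular, whether $\Gamma(\Omega;\alpha)\ge\gamma(D;\pi\alpha/4)$ for all planar convex domains remains open.

### The idea

Niclas and Seppecher [NS] reconstruct a slowly varying waveguide from its *locally resonant points*. These are the points where the frequency equals the cut-off frequency of the cross-section. A mode propagates on one side of such a point and is evanescent on the other. Very small changes of the cross-section therefore decide where the mode lives.

We use this mechanism in reverse, choosing the cross-sections so as to place the resonant points. A thin convex body is a waveguide, and the squared Robin cut-off frequency of a small section $K$ is about $\alpha|\partial K|/|K|$. Trimming a corner *lowers* this ratio, as is familiar from the Cheeger problem [KL]. So a convex rod in $\mathbb R^3$ can have two propagating zones separated by an evanescent one. In the plane the sections are intervals and there is only one propagating zone. Its length is essentially $L$.

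Two wells also cause the small gaps in [K] and, in hyperbolic space, in [B+]. The proofs below use Agmon's exponential weights and Moser's estimate for the logarithm of a positive solution.

## 2. Tools

Let $u=u_1>0$ and $u_2$ be orthonormal first and second eigenfunctions, and let $\mathcal V$ be their span. Norms are $L^2$ norms. We use these standard facts.

- Scaling: $\lambda_j(t\Omega;\alpha)=t^{-2}\lambda_j(\Omega;t\alpha)$.
- On a product domain eigenvalues add, so the gap is the smaller of the two gaps.
- Robin eigenvalues converge to Dirichlet eigenvalues as $\alpha\to\infty$.
- $\gamma(d;\alpha)$ is continuous, strictly increasing in $\alpha$, and decreasing in $d$ ([L, Theorem 2.1], [DS2, Lemma 3.1]).

**Slicing.** Write points as $z=(x,y)$ with $x\in\mathbb R$. Let $m(x)$ be the first Robin eigenvalue of the section of $\Omega$ at $x$, that is, the squared local cut-off frequency. Surface measure on $\partial\Omega$ dominates $dx$ times the boundary measure of the sections. Therefore

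$$Q(v)\ge\int_\Omega\big(v_x^2+m(x)v^2\big).\tag{1}$$

**Ground state transform.** For Lipschitz $f$, testing the equation for $u$ with $f^2u$ gives

$$Q(fu)-\lambda_1\|fu\|^2=\int_\Omega u^2|\nabla f|^2.\tag{2}$$

We also have Picone's inequality,

$$\int_\Omega u^2|\nabla(v/u)|^2\le Q(v)-\lambda_1\|v\|^2\qquad(v\in H^1(\Omega)).\tag{3}$$

For Lipschitz $v$, test with $v^2/(u+t)$, let $t\downarrow0$ and apply Fatou's lemma. The general case follows by density.

**Interior gradient bound.** The function $u(z)e^{t\sqrt{\lambda_1}}$ is positive and harmonic in $\Omega\times\mathbb R$. Hence

$$|\nabla\log u(z)|\le(n+1)/\operatorname{dist}(z,\partial\Omega).\tag{4}$$

**Two estimates on convex sets.** Let $K\subset\mathbb R^n$ be convex, with diameter $d$, and suppose it contains a ball $B(p,r)$. The divergence theorem for $|g|(z-p)$ gives

$$r\int_{\partial K}|g|\le\int_K\big(n|g|+d|\nabla g|\big).\tag{5}$$

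For a convex domain $U$ and $p\in U$, put $U_t=p+t(U-p)$. Then

$$\frac d{dt}\int_{U_t}v^2=\frac1t\int_{U_t}\big(nv^2+2v\,(z-p)\cdot\nabla v\big).$$

So for $0<\delta\le\frac12$ and $\|v\|_{L^2(U)}\le1$,

$$\int_{U\setminus U_{1-\delta}}v^2\le2\delta\big(n+2\|(z-p)\cdot\nabla v\|_{L^2(U)}\big).\tag{6}$$

**Lemma 5.** *Let $G\Subset\Omega$ be convex, and suppose that $\int_Gv^2\ge\frac12\|v\|^2$ for all $v\in\mathcal V$. Then*

$$\Gamma\ge\frac{\pi^2}{2(\operatorname{diam}G)^2}\Big(\frac{\inf_Gu}{\sup_Gu}\Big)^2 .$$

*Proof.* Choose $v\in\mathcal V$ with $\|v\|=1$ such that $f=v/u$ has mean zero on $G$. By (3) and the Payne–Weinberger inequality on $G$,

$$\Gamma\ge\int_Gu^2|\nabla f|^2\ge\frac{\pi^2(\inf_Gu)^2}{(\operatorname{diam}G)^2}\int_Gf^2 .$$

Finally, $\int_Gf^2\ge\frac12(\sup_Gu)^{-2}$. ∎

## 3. Dimension at least three: proof of Theorem 1

### 3.1. The upper bound

For $0\le s\le\frac18$, let

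$$K_s=\{(y_1,y_2):s<y_1<1,\ |y_2|<3y_1/4\}.$$

This is a triangle with one corner trimmed. It has perimeter $4-s$, area $\frac34(1-s^2)$ and diameter $\frac32$. It contains the disc of radius $\frac38$ centred at $(\frac58,0)$. The ratio

$$q(s)=\frac{|\partial K_s|}{|K_s|}=\frac{4(4-s)}{3(1-s^2)}$$

is strictly decreasing on $[0,\frac18]$, because $q'$ has the sign of $-1+8s-s^2$.

We first show that

$$\lambda_1(\varepsilon K_s;\alpha)\ge\frac\alpha\varepsilon q(s)-64\alpha^2.\tag{7}$$

Let $K=\varepsilon K_s$, so that $d/r=4$ in (5). Let $g=v^2$, and let $\bar g$ be its mean over $K$. On convex domains, $\int_K|g-\bar g|\le\frac d2\int_K|\nabla g|$ by [AD]. So (5) gives

$$\int_{\partial K}|g-\bar g|\le8\int_K|\nabla g|=16\int_K|v||\nabla v|.$$

Therefore

$$\int_K|\nabla v|^2+\alpha\int_{\partial K}v^2\ge\frac\alpha\varepsilon q(s)\int_Kv^2+\int_K\big(|\nabla v|^2-16\alpha|v||\nabla v|\big).$$

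Completing the square proves (7).

Now define the convex polytope

$$P_\varepsilon=\{(x,y_1,y_2):|x|<1,\ \varepsilon|x|/8<y_1<\varepsilon,\ |y_2|<3y_1/4\}.$$

Its section at $x$ is $\varepsilon K_{|x|/8}$.

**Proposition 6.** *There are absolute constants $c,C>0$ such that*

$$\Gamma(P_\varepsilon;\alpha)\le Ce^{-c\sqrt{\alpha/\varepsilon}}\qquad\text{whenever }C\varepsilon\le\alpha\le c/\varepsilon .$$

*Proof.* Use the trial function equal to $\sin4\pi x$ for $\frac34<x<1$ and to zero elsewhere. On the lateral faces, surface measure is at most $(1+\varepsilon^2)\,dx$ times arc length. Thus

$$\lambda_1\le16\pi^2+(1+\varepsilon^2)\frac\alpha\varepsilon\,q(3/32).$$

Put $\sigma=q(1/16)-q(3/32)>0$. By (7), and since $q<6$, for $|x|\le\frac12$ we have

$$m(x)-\lambda_1\ge\frac\alpha\varepsilon\Big(\sigma-64\alpha\varepsilon-6\varepsilon^2-\frac{16\pi^2\varepsilon}\alpha\Big)\ge\frac{\sigma\alpha}{2\varepsilon}=:2\kappa^2,$$

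provided $c$ is small and $C$ is large. So the ground state is evanescent in the middle of the rod.

Let $f=\sinh\big(\kappa(\frac12-|x|)_+\big)$. By (1) and (2),

$$2\kappa^2\int f^2u^2\le\int f'^2u^2\le\kappa^2\int(1+f^2)u^2 .$$

Hence $\int f^2u^2\le1$, and so

$$\rho:=\int_{\{|x|<1/4\}}u^2\le\sinh^{-2}(\kappa/4).$$

Let $g(x)=\max(-1,\min(1,4x))$. Since $u$ is even in $x$, the function $gu$ is orthogonal to $u$. Then (2) gives $\Gamma\le16\rho/(1-\rho)$, which is the claim. ∎

For $n>3$, replace $P_\varepsilon$ by $P_\varepsilon\times(0,\varepsilon)^{n-3}$. This does not increase the gap. The polytope contains a ball of radius $3\varepsilon/8$, and its diameter lies in $[2,3]$ for small $\varepsilon$. Take $\varepsilon=8r/D$ and rescale to diameter $D$. The inradius is then at least $r$, and the upper bound in Theorem 1 follows.

*Proof of Theorem 4(c).* Take these polytopes with $\varepsilon$ small. At $\alpha=1$ we have $\lambda_1\ge1$ by (1) and (7), so $\lambda_2/\lambda_1-1\le Ce^{-c/\sqrt\varepsilon}$. At $\alpha=\infty$ we have $\Gamma\ge\pi^2/3$ by [AC], and $\lambda_1\le C_n\varepsilon^{-2}$. Hence $\lambda_2/\lambda_1-1\ge c_n\varepsilon^2$ for all large $\alpha$. This exceeds the value at $\alpha=1$. ∎

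### 3.2. The lower bound

Rescale so that $D=1$, and assume $B(0,r)\subset\Omega$. Constants here depend only on $n$ and $\alpha$. Write $d(\zeta)=\operatorname{dist}(\zeta,\partial\Omega)$.

Comparison with the Dirichlet problem on $B(0,r)$ gives $\lambda_2\le Cr^{-2}$. By (6), the set $G=(1-\delta)\Omega$ satisfies the hypothesis of Lemma 5, with $\delta=c_1r$ for a small constant $c_1$. It therefore suffices to show that

$$|\log u(z)-\log u(0)|\le Cr^{-1/2}\qquad(z\in G).\tag{8}$$

**A chain from $z$ to $0$.** Put $N=\lceil r^{-1/2}\rceil$ and

$$z_i=(1-i^2/N^2)z,\qquad\rho_i=2(i+1)r\qquad(0\le i\le N).$$

Then $|z_{i+1}-z_i|\le\rho_i$. By convexity, $d(z_i)\ge r\max(\delta,i^2/N^2)\ge c\rho_i^2$.

Call a pair $(\zeta,\rho)$ *admissible* if $\zeta\in\Omega$ and $\rho^2\le C_0\,d(\zeta)$. Fix the constant $C_0$ so that every $(z_i,3\rho_i)$ is admissible.

**A local estimate.** Write $\Omega(\zeta,\rho)=\Omega\cap B(\zeta,\rho)$, and let $A(\zeta,\rho)$ be the mean of $\log u$ over this set. Convexity gives the doubling property $|\Omega(\zeta,t\rho)|\le t^n|\Omega(\zeta,\rho)|$ for $t\ge1$.

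Let $(\zeta,\rho)$ be admissible. Apply (3) to the radial piecewise linear cutoff that equals $1$ on $B(\zeta,\rho)$ and vanishes outside $B(\zeta,2\rho)$. Bound its boundary term by (5), with $g=1$ and $K=\Omega(\zeta,2\rho)$. This gives

$$\int_{\Omega(\zeta,\rho)}|\nabla\log u|^2\le\Big(\frac1{\rho^2}+\frac{n\alpha}{\min(2\rho,d(\zeta))}\Big)|\Omega(\zeta,2\rho)|\le\frac C{\rho^2}|\Omega(\zeta,\rho)|.$$

By the Payne–Weinberger inequality, the mean of $|\log u-A(\zeta,\rho)|^2$ over $\Omega(\zeta,\rho)$ is at most $C$. With doubling, for $\zeta'\in\Omega$ we obtain

$$|A(\zeta',\rho')-A(\zeta,\rho)|\le C\qquad\text{if }B(\zeta',\rho')\subset B(\zeta,\rho)\text{ and }\rho'\ge\rho/3.\tag{9}$$

**Conclusion.** Both $B(z_i,\rho_i)$ and $B(z_{i+1},\rho_{i+1})$ lie in $B(z_i,3\rho_i)$. So (9) gives $|A(z,\rho_0)-A(0,\rho_N)|\le CN$.

At each of $z$ and $0$, halve the radius until it is below $\delta r/2$. This takes $O(\log(1/r))$ steps, and by (9) each step changes the mean by at most $C$. By (4), the final mean is within $C$ of the value of $\log u$ at the centre. This proves (8), and with it Theorem 1. ∎

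## 4. Planar domains: proof of Theorem 2

By scaling, assume $w=1$. All constants in this section are absolute.

We have $W\le\mu<\pi^2$ and $|I|\ge1$. If $L\le1/\pi$, then $L=|J_{1/L^2}|=|I|\ge1$, which is absurd. So $L>1/\pi$.

Rescaling the one-dimensional Rayleigh quotient and using $h\le1$ gives $m\ge\mu/h\ge\mu+W$. Thus (1) yields

$$Q(v)-\mu\|v\|^2\ge\int_\Omega(v_x^2+Wv^2).\tag{10}$$

In particular $\lambda_1\ge\mu$.

**Step 1: trial functions.** Let $\phi$ be the normalized positive Robin ground state on $(0,1)$. It is a multiple of $\cos(\sqrt\mu(\eta-\frac12))$, so $\sin\pi\eta\le\phi(\eta)\le\sqrt2$.

Fix $M\ge1$ and put $J=J_{M/L^2}$ and $\ell=|J|$. Concavity of $|J_t|$ gives $L\le\ell\le ML$. For $0<\tau\le\frac12$, let

$$J^\tau=\{x\in J:\operatorname{dist}(x,\partial J)\ge\tau\ell\}.$$

The concave function $h\ge0$ attains the value $1$ on $\bar J$. The convex functions $a$ and $-b$ have oscillation at most $1$. Hence

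$$h\ge\tau,\qquad|a'|,|b'|\le\frac1{\tau\ell}\qquad\text{on }J^\tau.\tag{11}$$

For Lipschitz $\chi$ supported in $J^\tau$, define

$$\psi=\chi(x)\phi(\eta),\qquad\eta=\frac{y-a(x)}{h(x)}.$$

Then $\|\psi\|^2=\int\chi^2h\ge\tau\int\chi^2$, and $|\eta_x|\le\tau^{-2}L^{-1}$ on the support. Since $\int_0^1\phi'^2+\alpha(\phi(0)^2+\phi(1)^2)=\mu$, we get

$$Q(\psi)\le\int\Big[2\chi'^2+\frac{2\mu}{\tau^4L^2}\chi^2+\frac\mu h\Big(1+\frac1{\tau^2L^2}\Big)\chi^2\Big]dx .$$

Here the first two terms bound the integral of $\psi_x^2$. The third bounds the integral of $\psi_y^2$ together with the boundary term.

On $J^\tau$ we have $\mu(1/h-h)=W(1+h)/h\le2M/(\tau L^2)$. Therefore

$$Q(\psi)-\mu\|\psi\|^2\le2\int\chi'^2+\frac{32M}{\tau^4L^2}\int\chi^2.\tag{12}$$

**Step 2: the upper bound.** Take $M=1$ and $\tau=\frac14$, so that $J^\tau$ has length $L/2$. Let $\chi$ range over the span of its first two Dirichlet modes. By (12) and the min–max principle, there is an absolute constant $A\ge1$ with

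$$\mu\le\lambda_1<\lambda_2\le\mu+AL^{-2}.\tag{13}$$

This proves $\Gamma\le AL^{-2}$.

**Step 3: a core carrying half the mass.** From now on take $M=4A$, and let $U=\Omega\cap\{x\in J\}$. For $v\in\mathcal V$ with $\|v\|=1$, (10) and (13) give

$$\int_{\Omega\setminus U}v^2\le\frac14,\qquad\ell\|v_x\|\le M\sqrt A,\qquad\|v_y\|^2\le\lambda_2\le\pi^2(1+A).$$

Let $p$ be the midpoint of the vertical section over the midpoint of $J$, and put $U_t=p+t(U-p)$. The last two bounds give $\|(z-p)\cdot\nabla v\|_{L^2(U)}\le C$. By (6), there is an absolute $\delta\in(0,\frac14)$ such that $G=U_{1-2\delta}$ satisfies the hypothesis of Lemma 5.

Also $\operatorname{diam}G\le\ell+1\le(M+\pi)L$. So the theorem follows from Lemma 5 once we prove

$$\sup_Gu\le C\inf_Gu.\tag{14}$$

**Step 4: proof of (14).** By (11), the section through $p$ has length at least $\frac12$, and $|a'|,|b'|\le4/\ell$ on $J^{1/4}$. So $U$ contains the rectangle $|x-p_1|<\ell/32$, $|y-p_2|<1/8$. In particular it contains $B(p,\frac1{32\pi})$.

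Put $G'=U_{1-\delta}$ and $\rho=\delta/(32\pi)$. By convexity,

$$G+B(0,\rho)\subset G',\qquad G'+B(0,\rho)\subset\Omega .$$

The functions $y-a(x)$, $b(x)-y$ and $\operatorname{dist}(x,\partial J)$ are concave and positive on $U$. On $G'$ each is therefore at least $\delta$ times its value at $p$. So on $G'$ we have $x\in J^{\delta/2}$ and $\delta/4\le\eta\le1-\delta/4$.

Choose $0\le\chi\le1$, equal to $1$ on $J^{\delta/2}$, supported in $J^{\delta/4}$, with $|\chi'|\le4/(\delta\ell)$. The corresponding $\psi$ satisfies $c\le\psi\le\sqrt2$ on $G'$. Put $g=\log(u/\psi)$ on $G'$. By (3), (12) and $\lambda_1\ge\mu$,

$$\int_{G'}\psi^2|\nabla g|^2=\int_{G'}u^2|\nabla(\psi/u)|^2\le Q(\psi)-\mu\|\psi\|^2\le\frac CL .$$

Since $|G'|\le ML$, the Cauchy–Schwarz inequality gives $\int_{G'}|\nabla g|\le C$.

Let $z\in G$, and slide a disc of radius $\rho$ along the segment from $p$ to $z$. The disc stays in $G'$. Any given point is covered while the centre travels a distance of at most $2\rho$. So the means of $g$ over $B(p,\rho)$ and $B(z,\rho)$ differ by at most

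$$\frac{2\rho}{\pi\rho^2}\int_{G'}|\nabla g|\le C.$$

The same holds for $\log u$, because $\log\psi$ is bounded on $G'$. By (4), the mean of $\log u$ over either disc differs from its value at the centre by at most $3$. This proves (14), and with it Theorem 2. ∎

## 5. Thin planar domains: proof of Theorem 3

### 5.1. Removing the transverse mode

Let $\Omega$ be a convex domain in the strip $\{|y|<w/2\}$. Define $a,b,h,\mu,W$ from this strip as in the introduction. Write $\mu=k^2$, so that $k\tan(kw/2)=\alpha$. Put $\varphi(y)=\cos ky$ and $T(y)=k\tan ky$.

Integration by parts gives, for $f,g\in H^1(\Omega)$,

$$\mathcal E(f,g):=Q(\varphi f,\varphi g)-\mu\int_\Omega\varphi^2fg=\int_\Omega\varphi^2\nabla f\cdot\nabla g+\int_{\partial\Omega}\omega\,\varphi^2fg.\tag{15}$$

Here $\omega=\alpha-\nu_yT(y)$, and $\nu=(\nu_x,\nu_y)$ is the outer normal.

Let $Y=y/w$. Convexity of the tangent on $[0,\pi/2)$ gives $|T(y)|\le2\alpha|Y|$. By the Cauchy–Schwarz inequality,

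$$\omega\ge\alpha(1-2|Y||\nu_y|)\ge\alpha Z(Y)|\nu_x|,\qquad Z(Y)=\sqrt{1-4Y^2}.\tag{16}$$

The constant in Theorem 3 comes from $\int_{-1/2}^{1/2}Z=\pi/4$.

As $w\to0$, with $\alpha$ in a compact subset of $(0,\infty)$, the following hold uniformly on the strip:

$$\mu=\frac{2\alpha}w-\frac{\alpha^2}3+O(w),\qquad\varphi\to1,\qquad T'=\mu(1+o(1)),\qquad\omega=\alpha(1-2Y\nu_y)+o(1).\tag{17}$$

On the upper and lower boundary graphs, write $w^{-1}\omega\,ds=\omega_\pm(x)\,dx$. Then $\omega_\pm\ge0$. We have

$$w\,\omega_+=\alpha\big(\sqrt{1+b'^2}-1\big)+T(w/2)-T(b),$$

and there is a similar formula for $\omega_-$. Hence

$$\omega_++\omega_-=(1+o(1))W+O\big((a'^2+b'^2)/w\big).\tag{18}$$

### 5.2. Trapezoids with caps

We use three kinds of cap, each with a base of length $1$. To each we assign the number $\theta$, equal to the length of its free boundary minus twice its area.

| Cap | $\theta$ |
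|---|---|
| flat end (nothing attached) | $1$ |
| half-disc | $\pi/4$ |
| isosceles triangle of height $H$ | $\sqrt{4H^2+1}-H$ |

Fix $s\ge0$ and two caps, with numbers $\theta_0$ and $\theta_1$. If $s>0$, the second cap must be flat. Let $\Omega_w$ be the trapezoid

$$\{0<x<1,\ |y|<h(x)/2\},\qquad h(x)=w(1-swx/2),$$

with the caps, scaled by $w$, attached at $x=0$ and $x=1$. This domain is convex.

**Proposition 7.** *Let $w\to0$ and $\alpha_w\to\alpha>0$, and let $\mu=\lambda_1((0,w);\alpha_w)$. Then $\lambda_j(\Omega_w;\alpha_w)-\mu$ converges to the $j$-th eigenvalue of the form*

$$\mathfrak q(F)=\int_0^1(F'^2+\alpha sxF^2)\,dx+\alpha\theta_0F(0)^2+\alpha\theta_1F(1)^2,\qquad F\in H^1(0,1).$$

*Proof.* The numbers $\lambda_j-\mu$ are the eigenvalues of $w^{-1}\mathcal E$ relative to $w^{-1}\int\varphi^2f^2$.

By (18), $\omega_++\omega_-\to\alpha sx$ uniformly on $(0,1)$. By (17), on the free boundary of a rescaled cap the measure $w^{-1}\omega\,ds$ has density $\alpha(1-2Y\nu_y)+o(1)$. By the divergence theorem, its total mass tends to $\alpha\theta_i$. This is also true at a flat end.

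*Upper bound.* Take $f=F(x)$, extended by constants to the caps. Then $w^{-1}\mathcal E(f,f)\to\mathfrak q(F)$ and $w^{-1}\int\varphi^2f^2\to\int F^2$. Apply the min–max principle.

*Lower bound.* Suppose that $w^{-1}\mathcal E(f_w,f_w)$ and $w^{-1}\int f_w^2$ are bounded. The functions $g_w(x,\eta)=f_w(x,h(x)\eta)$ are bounded in $H^1\big((0,1)\times(-\frac12,\frac12)\big)$, and $\|\partial_\eta g_w\|=O(w)$. So a subsequence converges to a function $F(x)$, weakly in $H^1$ and strongly in $L^2$ of the square and of its boundary.

On a rescaled nonflat cap, the Dirichlet integral of $f_w$ is $O(w)$. Its trace on the base converges to the constant $F(0)$ or $F(1)$. So $f_w$ converges to that constant in $H^1$ of the rescaled cap, and hence in $L^2$ of its boundary. The unscaled caps have area $O(w^2)$, and $h'=O(w^2)$. It follows that

$$w^{-1}\int\varphi^2f_w^2\to\int_0^1F^2,\qquad\liminf w^{-1}\mathcal E(f_w,f_w)\ge\mathfrak q(F).$$

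Apply this, along a common subsequence, to the first $j$ eigenfunctions and their linear combinations. Their limits are orthonormal, so the min–max principle gives the lower bound. ∎

Take $s=0$ and two half-discs. Then $\Omega_w$ is a stadium of diameter $1+w$. With $t=D/(1+w)$,

$$\Gamma(t\Omega_w;\alpha)=t^{-2}\Gamma(\Omega_w;t\alpha)\longrightarrow D^{-2}\gamma(1;\pi D\alpha/4)=\gamma(D;\pi\alpha/4).$$

This proves the upper bound in Theorem 3. It also disproves the Robin gap conjecture in the plane.

### 5.3. No collapsing family does better

We use the following result.

> **Ashbaugh–Kielty** [AK, Theorem 1.4]. Let $V$ be bounded and convex on an interval of length $d$. The gap of $-d^2/dx^2+V$, with Robin parameters $\beta_0,\beta_1\ge0$ at the two ends, is at least $\gamma(d;\min(\beta_0,\beta_1))$.

Put $\beta=\pi\alpha/4$. Let $\Omega_j$ be convex domains of diameter $D$ with widths $w_j\to0$, and suppose $\Gamma(\Omega_j;\alpha)\to\Gamma_*<\infty$. We must show that $\Gamma_*\ge\gamma(D;\beta)$. We pass to subsequences freely and often omit the index $j$. Translate so that $h(0)=w$.

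**Step 1: the limiting potential.** By Theorem 2, $L\ge c_0>0$ along the sequence. By (13), which is scale invariant, $\lambda_1-\mu$ and $\lambda_2-\mu$ are bounded. We may assume $\lambda_1-\mu\to E$.

Extend $W_j$ by $+\infty$ outside $\bar I_j$. These functions are monotone on each side of $0$. By Helly's theorem, we may assume they converge pointwise to a convex function $V:\mathbb R\to[0,\infty]$.

Let $J$ be the interior of $\{V<\infty\}$. Then $c_0\le|J|\le D$, and $W_j\to\infty$ uniformly outside any neighbourhood of $\bar J$. Locally uniformly on $J$ we have

$$W_j\to V,\qquad h/w\to1,\qquad a',b'=O(w).$$

The second statement holds because $\mu\to\infty$, and the third by convexity. By (18), $\omega_++\omega_-\to V$ locally uniformly on $J$.

**Step 2: the limiting eigenfunctions.** In the coordinates $(x,Y)$, the domains become uniformly bounded convex sets $\tilde\Omega_j$, which contain a fixed disc for large $j$. They therefore have uniformly bounded $H^1$ extension operators [Ch]. We may assume that their indicator functions converge almost everywhere to that of a convex set $\tilde\Omega$. Then

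$$\tilde\Omega\cap\{x\in J\}=R:=J\times(-\tfrac12,\tfrac12).$$

For $i=1,2$, put $f_i=\sqrt w\,u_i/\varphi$. By (15), (16) and (10),

$$\int_{\tilde\Omega_j}\varphi^2f_if_l=\delta_{il},\qquad\int_{\tilde\Omega_j}\big(|\partial_xf_i|^2+w^{-2}|\partial_Yf_i|^2+W_jf_i^2\big)\le C .$$

So we may assume that the extensions of the $f_i$ converge weakly in $H^1$ and strongly in $L^2_{\rm loc}$. The limits vanish on $\tilde\Omega\setminus\bar R$. On $R$ they are functions $F_1(x)\ge0$ and $F_2(x)$, which lie in $H^1(J)$ and are orthonormal in $L^2(J)$.

The eigenvalue equation reads

$$\mathcal E(f_1,g)=(\lambda_1-\mu)\int_\Omega\varphi^2f_1g\qquad(g\in H^1(\Omega)).\tag{19}$$

Since $\partial_Yf_1\to0$ in $L^2$, the upper and lower traces of $f_1$ converge to $F_1$ in $L^2_{\rm loc}(J)$. Take $g=g(x)\in C_c^\infty(J)$ in (19), divide by $w$ and pass to the limit. This gives

$$-F_1''+VF_1=EF_1\quad\text{on }J.$$

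In particular $F_1$ is $C^2$ and positive on $J$.

**Step 3: the boundary condition.** Let $e$ be the right endpoint of $J$. For small $\tau>0$, let $\chi(x)$ be smooth and nondecreasing, equal to $0$ for $x\le e-2\tau$ and to $1$ for $x\ge e-\tau$. By (16) and integration along horizontal lines,

$$\int_{\partial\Omega}\omega\varphi^2\chi f_1^2\ge\alpha\int_{\partial\Omega}Z\varphi^2\chi f_1^2\,\nu_x=\alpha\int_\Omega Z\varphi^2\,\partial_x(\chi f_1^2).$$

Take $g=\chi f_1$ in (19), use this inequality, and drop the nonnegative term $\int\varphi^2\chi|\nabla f_1|^2$. We obtain

$$\int_{\tilde\Omega_j}\varphi^2\big(\chi'f_1\partial_xf_1+\alpha Z\,\partial_x(\chi f_1^2)\big)\le(\lambda_1-\mu)\int_{\tilde\Omega_j}\varphi^2\chi f_1^2 .$$

Each term contains at most one derivative of $f_1$, so we can pass to the limit:

$$\int_J\chi'F_1F_1'+\beta F_1(e)^2\le E\int_J\chi F_1^2=O(\tau).$$

Here $\chi'$ is a probability density supported in $[e-2\tau,e-\tau]$. If $F_1(e)>0$, letting $\tau\to0$ gives

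$$\limsup_{x\uparrow e}\big(-F_1'/F_1\big)\ge\beta .$$

If $F_1(e)=0$, then $\log F_1\to-\infty$ and this upper limit is $+\infty$. The left endpoint is treated symmetrically.

**Step 4: conclusion.** Put $g=F_2/F_1$. By (3),

$$\int_{\tilde\Omega_j}\varphi^2f_1^{-2}(f_1\partial_xf_2-f_2\partial_xf_1)^2\le\Gamma(\Omega_j;\alpha).$$

So for every bounded function $\xi(x)$,

$$\int_{\tilde\Omega_j}\varphi^2\big[2\xi(f_1\partial_xf_2-f_2\partial_xf_1)-\xi^2f_1^2\big]\le\Gamma(\Omega_j;\alpha).$$

Pass to the limit, and then take the supremum over $\xi$. This gives $\int_Jg'^2F_1^2\le\Gamma_*$.

Fix $0<\beta'<\beta$. By Step 3, there are intervals $J^{(m)}\Subset J$, increasing to $J$, on which $F_1$ satisfies Robin conditions with both parameters at least $\beta'$. Being positive, $F_1$ is the ground state of $-d^2/dx^2+V$ on $J^{(m)}$ with these conditions. The Ashbaugh–Kielty theorem and the ground state transform give

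$$\gamma(D;\beta')\min_{t\in\mathbb R}\int_{J^{(m)}}(F_2-tF_1)^2\le\int_{J^{(m)}}g'^2F_1^2\le\Gamma_* .$$

By orthonormality, the minimum tends to $1$ as $m\to\infty$. Letting $\beta'\uparrow\beta$ gives $\Gamma_*\ge\gamma(D;\beta)$. Theorem 3 is proved. ∎

## 6. Dependence on the parameter: proof of Theorem 4(a) and (b)

Apply Proposition 7 with a flat right end and $\alpha=t/s$, where $t,s>0$. The limiting form is

$$\int_0^1(F'^2+txF^2)\,dx+\frac{t\theta_0}sF(0)^2+\frac tsF(1)^2 .$$

Its eigenvalues depend continuously on the two boundary coefficients in $[0,\infty]$.

In dimension $n$, use the convex polytope $\Pi=\Omega_w\times(0,w)^{n-2}$. Each added factor has gap at least $\pi^2/w^2$. So for fixed $t,s$ and small $w$,

$$\lambda_i(\Pi)=\lambda_i(\Omega_w)+(n-2)\mu,\qquad i=1,2.$$

In both parts below we let $w\to0$ first, and then $s\to\infty$.

**(a)** Let the left cap be the triangle of height $s^2$, so that $\theta_0/s\to\infty$. Then $\Gamma(\Pi;t/s)$ tends to the gap $\Phi(t)$ of $-d^2/dx^2+tx$ on $(0,1)$ with $F(0)=F'(1)=0$. First-order perturbation theory gives

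$$\Phi'(0)=\int_0^1x\Big(2\sin^2\frac{3\pi x}2-2\sin^2\frac{\pi x}2\Big)dx=-\frac{16}{9\pi^2}<0 .$$

The sign of this derivative was noted in [AK, §3]. Fix a small $t>0$ with $\Phi(2t)<\Phi(t)$. For large $s$ and then small $w$, we get $\Gamma(\Pi;2t/s)<\Gamma(\Pi;t/s)$.

**(b)** Let the left end be flat. By (17) and Proposition 7,

$$\lambda_2(\Pi;t/s)-\frac{2(n-1)t}{sw}\longrightarrow\Psi(t),\tag{20}$$

where $\Psi(t)$ is the second Neumann eigenvalue of $-d^2/dx^2+tx$ on $(0,1)$.

Let $e_0=1$ and $e_m=\sqrt2\cos m\pi x$ for $m\ge1$. Put $c_m=\int_0^1(x-\frac12)e_1e_m$. Then $c_0^2=8/\pi^4$, and $\sum_mc_m^2\le\frac14$ by Parseval's identity. Second-order perturbation theory gives

$$\frac{\pi^2}2\Psi''(0)=\sum_{m\ne1}\frac{c_m^2}{1-m^2}\ge c_0^2-\frac13\Big(\frac14-c_0^2\Big)=\frac{32}{3\pi^4}-\frac1{12}>0 .$$

Fix a small $t>0$ with $\Psi(t)+\Psi(3t)>2\Psi(2t)$. The term subtracted in (20) is linear in $t$. So for large $s$ and then small $w$,

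$$\lambda_2(\Pi;t/s)+\lambda_2(\Pi;3t/s)>2\lambda_2(\Pi;2t/s).$$

Thus $\lambda_2(\Pi;\cdot)$ is not concave. ∎

## References

[AC] B. Andrews, J. Clutterbuck, *Proof of the fundamental gap conjecture*, J. Amer. Math. Soc. 24 (2011).

[ACH1] B. Andrews, J. Clutterbuck, D. Hauer, *Non-concavity of the Robin ground state*, Camb. J. Math. 8 (2020); arXiv:1711.02779.

[ACH2] B. Andrews, J. Clutterbuck, D. Hauer, *The fundamental gap for a one-dimensional Schrödinger operator with Robin boundary conditions*, Proc. Amer. Math. Soc. 149 (2021).

[AD] G. Acosta, R. Durán, *An optimal Poincaré inequality in $L^1$ for convex domains*, Proc. Amer. Math. Soc. 132 (2004).

[AK] M. Ashbaugh, D. Kielty, *Spectral gaps of 1-D Robin Schrödinger operators with single-well potentials*, J. Math. Phys. 61 (2020); arXiv:2006.00308.

[Be] M. Bebendorf, *A note on the Poincaré inequality for convex domains*, Z. Anal. Anwendungen 22 (2003).

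[B+] T. Bourni, J. Clutterbuck, X. H. Nguyen, A. Stancu, G. Wei, V.-M. Wheeler, *The vanishing of the fundamental gap of convex domains in $\mathbb H^n$*, Ann. Henri Poincaré 23 (2022).

[CF] G. Crasta, I. Fragalà, *Concavity properties of solutions to Robin problems*, Camb. J. Math. 9 (2021).

[Ch] D. Chenais, *On the existence of a solution in a domain identification problem*, J. Math. Anal. Appl. 52 (1975).

[DS1] G. Dai, Y. Sun, *Upper bounds for the ratio of the first two eigenvalues of the Robin Laplacian*, arXiv:2511.20988.

[DS2] G. Dai, Y. Sun, *Robin eigenvalue ratios: monotonicity on boxes and counterexamples*, arXiv:2609.23544.

[J] D. Jerison, *The diameter of the first nodal line of a convex domain*, Ann. of Math. 141 (1995).

[K] D. Kielty, *Degeneration of the spectral gap with negative Robin parameter*, arXiv:2105.02323.

[KL] B. Kawohl, T. Lachand-Robert, *Characterization of Cheeger sets for convex subsets of the plane*, Pacific J. Math. 225 (2006).

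[L] R. Laugesen, *The Robin Laplacian – spectral conjectures, rectangular theorems*, J. Math. Phys. 60 (2019); arXiv:1905.07658.

[NS] A. Niclas, L. Seppecher, *Reconstruction of smooth shape defects in waveguides using locally resonant frequencies*, arXiv:2206.06441.

[PW] L. Payne, H. Weinberger, *An optimal Poincaré inequality for convex domains*, Arch. Rational Mech. Anal. 5 (1960).

[R] *Concavity properties of Robin solutions on $C^{3,1}$ uniformly convex domains*, arXiv:2609.06223.

[S] R. Smits, *Spectral gaps and rates to equilibrium for diffusions in convex domains*, Michigan Math. J. 43 (1996).
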